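\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Spl}{\mathcal{S}}
\newcommand{\Oh}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\conv}{conv}

\title{Smooth finite elements of minimal degree in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $C^r$ piecewise polynomial on a connected domain that is not a single polynomial has degree at least $r+1$. Finite elements attaining this bound on arbitrary simplicial meshes, after each simplex is split into smaller pieces, are known in the plane and, for $r=1$, in three dimensions.

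We construct such elements for every $r$ and in every dimension. The split is fixed in barycentric coordinates, the degrees of freedom are derivatives of order at most $r$, and the approximation order is optimal. The main step is an extension theorem for splines of maximal smoothness, which we prove with chain complexes of the kind used in the theory of scissors congruence.

We also construct discrete de Rham complexes of maximal smoothness in every dimension, and show that simplex splines with knots in general position span all compactly supported splines of maximal smoothness.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic problem of finite element theory is to build a $C^r$ piecewise polynomial on a triangulated domain in $\R^n$, one simplex at a time, from data attached to the faces of that simplex. How small can the degree be? For $r=0$, linear interpolation at the vertices works. For $r\geq 1$, the elements that use one polynomial per simplex have high degree. It is $4r+1$ in the plane \cite{BZ}, and $2^nr+1$ for the elements of Hu, Lin and Wu in $\R^n$ \cite{HLW}.

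The classical way to lower the degree is to split each simplex into smaller cells. The result is called a \emph{macro-element}; see \cite{LS} for a survey. No split can bring the degree below $r+1$, since a $C^r$ piecewise polynomial of degree at most $r$ is locally a single polynomial. The problem we consider is whether this lower bound is always attained.

Powell and Sabin attained it for $n=2$ and $r=1$ \cite{PS}. Wang and Shi gave planar splits for higher $r$ \cite{WS}, and Lyche, Manni and Speleers developed the $C^2$ cubic case in detail \cite{LMS}. Much less is known beyond the plane. The $C^1$ quadratic elements of Worsey and Piper in $\R^3$ \cite{WP}, and of Sorokina and Worsey in $\R^n$ \cite{SW}, impose geometric constraints on the mesh. Schumaker, Sorokina and Worsey removed the constraints for $n=3$ by using a finer split \cite{SSW}. To our knowledge, the problem has been open for $n=3$, $r\geq2$ and for $n\geq4$, $r\geq1$.

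We settle all of these cases. By a \emph{split} we mean a finite set of hyperplanes, given by equations in barycentric coordinates and invariant under permutations of those coordinates. A split cuts every $n$-simplex into convex cells, compatibly along common faces.

\begin{thm}[Macro-elements of minimal degree]\label{main}
Let $n\geq1$, $r\geq0$ and $m=r+1$. There is a split with the following property. Each $n$-simplex $T\subset\R^n$ carries a space $E(T)$ of $C^r$ functions that are polynomials of degree at most $m$ on the cells. These spaces contain all polynomials of degree at most $m$ and are preserved by affine isomorphisms.

Moreover, each simplex $\tau\subset\R^n$, of any dimension, carries a finite set $\Lambda_\tau$ of functionals, each a derivative of order at most $r$ at a point of $\tau$, such that:
\begin{enumerate}
\item[(a)] The functionals attached to the faces of $T$, including $T$ itself, form a basis of the dual of $E(T)$.
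\item[(b)] If $\tau$ is a common face of $T$ and $T'$, and $u\in E(T)$ and $u'\in E(T')$ agree on the functionals attached to the faces of $\tau$, then their derivatives of order at most $r$ agree on $\tau$.
\item[(c)] If $T$ has diameter $h$, the interpolant $\Pi u\in E(T)$ of $u\in C^{m+1}(T)$ satisfies
\[ \|D^s(u-\Pi u)\|_{L^\infty(T)}\leq C\,h^{m+1-s}\,\|D^{m+1}u\|_{L^\infty(T)},\qquad 0\leq s\leq m. \]
The constant depends only on $n$, $r$ and an upper bound for the ratio of $h$ to the inradius of $T$.
\end{enumerate}
\end{thm}

Thus every simplicial mesh carries an $H^m$-conforming finite element space of degree $m$, with a basis supported on stars of faces.

The difficulty is that data on the boundary of a simplex normally satisfy hidden compatibility conditions along the faces of lower dimension. We show that these conditions all disappear after subdivision. A \emph{spline of degree $m$} on a polyhedron $X\subset\R^n$, of any dimension, is a field of $(m-1)$-jets along $X$ that comes piecewise from polynomials of degree at most $m$ (Definition \ref{spline}).

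\begin{thm}[Extension]\label{extension}
Let $X\subseteq X'\subset\R^n$ be polyhedra. Every spline of degree $m$ on $X$ extends to a spline of degree $m$ on $X'$. It also extends to a $C^{m-1}$ piecewise polynomial of degree at most $m$ on $\R^n$, with compact support in any given neighborhood of $X$.
\end{thm}

The same tool applies to differential forms. Smooth de Rham complexes on particular splits are constructed in \cite{CH,FGN,GLN}, where they are motivated by the Stokes equations. We obtain complexes in every dimension in which each term is as smooth as its degree allows.

\begin{thm}[De Rham complexes]\label{derham}
Let $m\geq n\geq 1$. There are a split and macro-elements $E^0,\dots,E^n$, preserved by affine isomorphisms, with the following properties. The space $E^q(T)$ consists of $q$-forms of class $C^{m-q-1}$ and piecewise degree at most $m-q$, and it contains all polynomial $q$-forms of that degree. For every mesh $K$, the assembled spaces form a complex
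\[ 0\to E^0(K)\xrightarrow{\ d\ }E^1(K)\xrightarrow{\ d\ }\cdots\xrightarrow{\ d\ }E^n(K)\to0 \]
whose cohomology is $H^*(|K|;\R)$.
\end{thm}

Here $C^{-1}$ imposes no continuity. For $m=n$ the last map is the divergence, from continuous piecewise linear vector fields to piecewise constants.

Finally, Curry and Schoenberg showed that B-splines span the splines in one variable \cite{CS}. Their multivariate counterparts are the simplex splines $M_Z$ of de Boor and Micchelli \cite{dB,Mi}, recalled in Section \ref{sec:simplex}.

\begin{thm}[Simplex splines span]\label{span}
Let $m\geq1$. Every compactly supported $C^{m-1}$ piecewise polynomial of degree at most $m$ on $\R^n$ is a finite linear combination of simplex splines $M_Z$, where each $Z$ consists of $n+m+1$ points in general position.
\end{thm}

The proofs rest on a cut-and-paste construction. Instead of solving smoothness equations on a given subdivision, we use signed sums of overlapping simplices, each carrying a polynomial. Joining to $m+1$ generic points at once turns out to remove every obstruction to filling in a boundary. The subdivision is read off afterwards.

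\begin{rmk}
Several ingredients have earlier sources. The passage from chains on tuples of points to signed sums of indicator functions comes from the homological theory of scissors congruence \cite{Du}. Complexes of polynomials modulo smoothness ideals, on a fixed subdivision, are due to Billera \cite{Bi} and were developed by Schenck and Stillman \cite{SS}. Our description of an element by its spaces of traces follows the finite element systems of Christiansen and Hu \cite{CH}.

Simplex splines already give locally supported $C^{m-1}$ spaces of degree $m$ that reproduce polynomials \cite{DMS}. Those spaces use auxiliary knots around the vertices of the mesh, and do not come from a fixed split of each simplex.
\end{rmk}

\begin{rmk}
Our splits have many cells, and we make no attempt to minimize their number. The results determine the least possible degree. We do not claim that the elements are efficient to compute with.
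\end{rmk}

\subsection*{Conventions and notations}
A polyhedron is a finite union of compact convex polytopes, and ``piecewise'' refers to finitely many polyhedral pieces. A \emph{mesh} is a finite geometric simplicial complex in $\R^n$ whose maximal simplices have dimension $n$. We use freely that a polyhedron has a triangulation in which finitely many given subpolyhedra are subcomplexes \cite[Chapter 2]{RS}. We write $P_m$ for the polynomials on $\R^n$ of degree at most $m$. Multiplication identifies $\Sym^m(P_1)$ with $P_m$. Unless stated otherwise, $m,n\geq1$.

\section{Splines on polyhedra}

In this section we define splines on polyhedra of arbitrary dimension and record three elementary facts about them.

\begin{df}\label{spline}
Let $X\subset\R^n$ be a polyhedron. A \emph{spline of degree $m$} on $X$ is a family $F=(F_\alpha)$ of functions on $X$, indexed by the multi-indices $\alpha\in\mathbb N^n$ with $|\alpha|\leq m-1$, with the following property: $X$ is a finite union of convex polytopes, on each of which there is a $p\in P_m$ with $F_\alpha=\partial^\alpha p$ for all $\alpha$. The vector space of splines is denoted $\Spl_m(X)$.
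\end{df}

The functions $F_\alpha$ are continuous. Splines restrict to subpolyhedra, and splines on $X$ and $X'$ that agree on $X\cap X'$ glue to a spline on $X\cup X'$. Affine automorphisms of $\R^n$ transport splines by the chain rule.

\begin{ex}
If $X$ is the closure of its interior, then $F$ is determined by $F_0$. In this case $\Spl_m(X)$ is the space of piecewise polynomials of degree at most $m$ that are $C^{m-1}$ up to the boundary.
\end{ex}

\begin{ex}\label{corner}
Let $m=2$, and let $X\subset\R^2$ be the union of the unit segments on the two positive coordinate axes. Take the $1$-jet of $xy$ on the horizontal segment and zero on the vertical one. These agree at the origin, so they define a spline. It has no extension that is $C^2$ near the origin, since the two segments prescribe different mixed derivatives there. On the other hand, it is extended by the $C^1$ function
\[ \tfrac14\bigl(5(x-y)_+^2-8(2x-y)_+^2+3(3x-y)_+^2\bigr). \]
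Three creases absorb the discrepancy because three pairwise non-proportional squares span the binary quadratic forms.
\end{ex}

For $X\subseteq\R^n$, let $X^\perp\subseteq P_1$ be the space of affine functions vanishing on $X$, and put
\[ I(X)=\Sym^m(X^\perp)\subseteq P_m. \]
This depends only on the affine hull of $X$, and $I(\varnothing)=P_m$.

\begin{lem}\label{ideal}
If $X$ is convex and nonempty, then $I(X)$ is the set of $p\in P_m$ whose derivatives of order at most $m-1$ vanish on $X$.
\end{lem}

\begin{proof}
Choose affine coordinates $(x,y)$ in which the affine hull of $X$ is $\{y=0\}$. The derivatives vanish exactly when each monomial of $p$ has degree at least $m$ in $y$. Since $\deg p\leq m$, this says that $p$ is a form of degree $m$ in $y$ alone.
\end{proof}

\begin{lem}\label{walls}
Let a convex $n$-polytope $\tau$ be cut into cells by finitely many hyperplanes, and assign a polynomial in $P_m$ to each cell. Suppose that whenever two cells share a facet, spanning a hyperplane $H$, their polynomials differ by an element of $I(H)$. Then these polynomials define a spline on $\tau$.
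\end{lem}

\begin{proof}
Two cells containing a point $x$ are joined by a sequence of cells in which consecutive ones share a facet containing $x$. To find it, follow a generic segment in $\tau$ close to $x$. By Lemma \ref{ideal}, all the corresponding polynomials have the same $(m-1)$-jet at $x$.
\end{proof}

\begin{lem}\label{normal}
Let $X\subset\R^k\times\{0\}\subset\R^n$, and write $\Spl^{(k)}$ for splines formed in $\R^k$. There is an isomorphism, compatible with restriction,
\[ \Spl_m(X)\cong\bigoplus_{\beta\in\mathbb N^{n-k},\ |\beta|\leq m-1}y^\beta\,\Spl^{(k)}_{m-|\beta|}(X). \]
\end{lem}

\begin{proof}
Write $p=\sum_\beta y^\beta p_\beta(x)$ with $\deg p_\beta\leq m-|\beta|$. The $(m-1)$-jet of $p$ at $(x,0)$ is the same data as the $(m-|\beta|-1)$-jets at $x$ of the $p_\beta$ with $|\beta|\leq m-1$. Apply this on each piece, passing to a common subdivision to define the inverse.
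\end{proof}

\section{Chains with polynomial coefficients}

We next prove the homological statement that generalizes Example \ref{corner}.

Let $L$ be a finite abstract simplicial complex whose vertices are points of $\R^n$. The convex hulls of its simplices are allowed to overlap. Let $C_*(L;P_m)$ be its augmented oriented chain complex with coefficients in $P_m$, so that the empty simplex lies in degree $-1$. If $\sigma'\subseteq\sigma$, then $I(\sigma)\subseteq I(\sigma')$. We therefore have a subcomplex and a quotient complex
\[ C_i(L;I)=\bigoplus_{\dim\sigma=i}I(\sigma),\qquad C_i(L;J)=\bigoplus_{\dim\sigma=i}P_m/I(\sigma). \]
By Lemma \ref{ideal}, a coefficient in the second complex is the $(m-1)$-jet of a polynomial along $\conv\sigma$.

\begin{df}\label{generic}
Let $K$ be such a complex in which every simplex is affinely independent. A set $Y$ of $m+1$ points, none a vertex of $K$, is \emph{generic for $K$} if $\sigma\cup S$ is affinely independent whenever $\sigma\in K$, $S\subseteq Y$ and $|\sigma|+|S|\leq n+1$. The \emph{join} $K*Y$ is the complex of all sets $\sigma\cup S$ with $\sigma\in K$ and $S\subseteq Y$. Both $\sigma$ and $S$ may be empty.
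\end{df}

Every nonempty open set contains a generic $Y$, because each successive point only has to avoid finitely many proper affine subspaces.

\begin{lem}\label{koszul}
Let $U$ be a real vector space of dimension $k\geq2$. Let $H_0,\dots,H_m$ be linear hyperplanes such that every intersection $H_S=\bigcap_{i\in S}H_i$ has dimension $\max(0,k-|S|)$. Then the complex
\[ \cdots\to\bigoplus_{|S|=2}\Sym^m H_S\to\bigoplus_{i}\Sym^m H_i\to\Sym^m U\to0, \]
whose maps are alternating sums of inclusions, is exact.
\end{lem}

\begin{proof}
The projective hyperplanes $D_i=\mathbb P(H_i)$ form a simple normal crossings divisor of degree $m+1$ in $\mathbb P(U)=\mathbb P^{k-1}$. Twisting the Mayer--Vietoris resolution of its ideal sheaf by $\Oh(m)$ gives an exact sequence
\[ 0\to\Oh(-1)\to\Oh(m)\to\bigoplus_i\Oh_{D_i}(m)\to\bigoplus_{i<j}\Oh_{D_i\cap D_j}(m)\to\cdots. \]
None of these sheaves has higher cohomology, and $\Oh(-1)$ has no nonzero sections because $k\geq2$ \cite[Theorem III.5.1]{Ha}. So the global sections of the terms after $\Oh(-1)$ form an exact complex. It consists of the forms of degree $m$ on the spaces $H_S$, and is dual to the complex in the statement.
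\end{proof}

\begin{prop}\label{join}
Let $Y$ be generic for $K$.
\begin{enumerate}
\item[(a)] The homology of $C_*(K*Y;I)$ is concentrated in degree $n-1$. An $(n-1)$-cycle in this complex is zero if its coefficients on the simplices of $K$ are zero.
\item[(b)] Every $(n-1)$-cycle in $C_*(K*Y;J)$ is a boundary.
\end{enumerate}
\end{prop}

\begin{proof}
Filter $C_*(K*Y;I)$ by the dimension of $\sigma$ in $\sigma\cup S$. The associated graded complex is a sum over $\sigma\in K$. Up to shift and sign, the summand for $\sigma$ is the complex of Lemma \ref{koszul} for
\[ U=\sigma^\perp,\qquad H_y=(\sigma\cup\{y\})^\perp\quad(y\in Y). \]
Here $\dim U=n-\dim\sigma$, and genericity gives the required dimensions of the intersections. The summand is therefore exact when $\dim\sigma\leq n-2$, including when $\sigma$ is empty. Hence $C_*(K^{(n-2)}*Y;I)$ is exact.

If $\dim\sigma\geq n-1$, then $\sigma\cup S$ affinely spans $\R^n$, and $I(\sigma\cup S)=0$, unless $\dim\sigma=n-1$ and $S=\varnothing$. So the quotient of $C_*(K*Y;I)$ by this exact subcomplex is $C_{n-1}(K;I)$, placed in degree $n-1$. Since also $C_n(K*Y;I)=0$, this proves (a).

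The join is a cone, so $C_*(K*Y;P_m)$ is exact. Hence $H_{n-1}(K*Y;J)\cong H_{n-2}(K*Y;I)=0$, which is (b).
\end{proof}

It remains to turn chains into functions. All simplices of $K*Y$ of dimension at most $n$ are affinely independent. For $c=\sum_\rho p_\rho\,\rho\in C_n(K*Y;P_m)$, with each $\rho$ positively oriented, put
\[ f_c=\sum_\rho p_\rho\,\mathbf 1_{\conv\rho}. \]
This function is polynomial on each open chamber of the arrangement of hyperplanes spanned by the $(n-1)$-simplices of $K*Y$.

Let $H$ be one of these hyperplanes. Choose a side $H^+$, and orient $H$ as its boundary. Let $x\in H$ lie on no other hyperplane of the arrangement. The \emph{jump} of a piecewise polynomial at $x$ is its polynomial on the adjacent chamber in $H^+$, minus its polynomial on the other adjacent chamber. For an $(n-1)$-chain $b=\sum b_\sigma\sigma$, with the simplices in $H$ oriented like $H$, put
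\[ b\langle x\rangle=\sum_{\sigma\subset H,\ x\in\conv\sigma}b_\sigma\ \in P_m. \]
Note that $b\langle x\rangle\in I(H)$ if $b\in C_{n-1}(K*Y;I)$.

\begin{lem}\label{jump}
The jump of $f_c$ at $x$ is $(\partial c)\langle x\rangle$.
\end{lem}

\begin{proof}
By linearity, take $c=p\,\rho$. Both sides vanish unless $x$ lies in a facet of $\conv\rho$ contained in $H$. In that case both equal $p$ if $\rho\subset H^+$, and $-p$ otherwise.
\end{proof}

\section{The extension theorem}

In this section we fill in the boundary of one simplex, and deduce Theorem \ref{extension}.

\begin{prop}\label{fill}
For every simplex $\tau\subset\R^n$, the restriction $\Spl_m(\tau)\to\Spl_m(\partial\tau)$ is surjective.
\end{prop}

\begin{proof}
There is nothing to prove for a vertex. By Lemma \ref{normal}, it suffices to treat the case $\dim\tau=n$, for all $n$ and $m$.

Let $F\in\Spl_m(\partial\tau)$. Choose a triangulation $K$ of $\partial\tau$ such that $F$ is the jet of a polynomial $p_\sigma\in P_m$ on each $(n-1)$-simplex $\sigma$. Give these simplices the boundary orientation and put
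\[ z=\sum_\sigma p_\sigma\,\sigma. \]
For $n\geq2$, each $(n-2)$-simplex of $K$ lies in exactly two $(n-1)$-simplices. They induce opposite orientations on it, and their polynomials have the same jet along it. So $z$ is a cycle in $C_*(K;J)$. This also holds for $n=1$, because $C_{-1}(K;J)=0$.

Choose a generic $Y$ in the interior of $\tau$. By Proposition \ref{join}(b), there are $c\in C_n(K*Y;P_m)$ and $b\in C_{n-1}(K*Y;I)$ with
\[ \partial c=z+b. \]
By convexity, $f_c$ vanishes outside $\tau$.

Let $H$ be a hyperplane of the arrangement. If $H$ meets the interior of $\tau$, it contains no $(n-1)$-simplex of $K$. By Lemma \ref{jump}, the jumps of $f_c$ along $H$ are then the polynomials $b\langle x\rangle\in I(H)$. So $f_c$ defines a spline on $\tau$ by Lemma \ref{walls}.

Now let $H$ contain a facet of $\tau$, and take $H^+\supset\tau$. At a generic point of an $(n-1)$-simplex $\sigma\subset H$ of $K$, the jump of $f_c$ is its polynomial on the inner side. By Lemma \ref{jump}, this polynomial is congruent to $p_\sigma$ modulo $I(H)$. So our spline agrees with $F$ on a dense subset of $\partial\tau$, and hence everywhere on $\partial\tau$.
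\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
Triangulate $X'$ with $X$ as a subcomplex. Extend over the remaining simplices in order of increasing dimension, using Proposition \ref{fill}.

For the second statement, choose a finite union of cubes $N$, inside the given neighborhood, whose interior contains $X$. Prescribe the zero spline on the frontier of $N$. Extend over $N$ by the first statement, and then by zero to $\R^n$.
\end{proof}

In particular, a spline can be cut off away from a polyhedron without raising its degree or lowering its smoothness.

\section{Macro-elements}\label{sec:macro}

The spaces $\Spl_m(\tau)$ are infinite-dimensional when $\dim\tau>0$. In this section we extract finite-dimensional subspaces that keep the extension property, and prove Theorem \ref{main}.

\begin{df}\label{system}
A \emph{system} assigns to every simplex $\tau\subset\R^n$ a finite-dimensional subspace $E(\tau)\subseteq\Spl_m(\tau)$. For a finite geometric simplicial complex $K$, write $E(K)$ for the splines on $|K|$ whose restriction to each $\tau\in K$ lies in $E(\tau)$. We require that
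\begin{itemize}
\item each affine automorphism $g$ of $\R^n$ carries $E(\tau)$ to $E(g\tau)$;
\item $E(\tau)$ contains the jets of all polynomials in $P_m$;
\item restriction maps $E(\tau)$ onto $E(\partial\tau)$.
\end{itemize}
The kernel of this restriction is denoted $E_0(\tau)$.
\end{df}

Let $\Gamma_\tau$ be the group of affine automorphisms of $\R^n$ that preserve $\tau$. It is infinite when $\dim\tau<n$, but it acts on the points of $\tau$ through a finite group.

\begin{lem}\label{hull}
The $\Gamma_\tau$-translates of a finite-dimensional subspace of $\Spl_m(\tau)$ span a finite-dimensional space. All elements of this span are polynomial on the cells of a single split of $\tau$.
\end{lem}

\begin{proof}
Choose finitely many hyperplanes in the affine hull of $\tau$ such that each element of a basis is the jet of a polynomial on each cell. Add their images under all permutations of the vertices. The splines that are polynomial on the resulting cells form a finite-dimensional $\Gamma_\tau$-invariant space.
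\end{proof}

\begin{prop}\label{exists}
Systems exist.
\end{prop}

\begin{proof}
Suppose $E$ has been defined in dimensions less than $k$, and fix a $k$-simplex $\tau$. The space $E(\partial\tau)$ is finite-dimensional and $\Gamma_\tau$-invariant. Its preimage $W\subseteq\Spl_m(\tau)$ is invariant and contains the polynomials. By Proposition \ref{fill}, some finite-dimensional subspace of $W$ contains the polynomials and maps onto $E(\partial\tau)$. Let $E(\tau)\subseteq W$ be the span of its translates, which is finite-dimensional by Lemma \ref{hull}.

Transport $E(\tau)$ to the other $k$-simplices by affine automorphisms. The result is independent of the automorphism chosen, by $\Gamma_\tau$-invariance.
\end{proof}

Fix a system. We now choose its degrees of freedom. Let $\hat\tau_k=\conv(0,e_1,\dots,e_k)$. The functionals $F\mapsto F_\alpha(x)$, with $x$ in the relative interior of $\hat\tau_k$, separate the elements of $E_0(\hat\tau_k)$. Choose among them a basis $\hat\Lambda_k$ of the dual space.

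Call an affine automorphism \emph{admissible} for a $k$-simplex $\tau$ if it maps $\hat\tau_k$ onto $\tau$, and its linear part maps $e_{k+1},\dots,e_n$ to an orthonormal basis of the normal space of $\tau$. Choose an admissible map $g_\tau$ for each $\tau$, and use it to transport $\hat\Lambda_k$ to a set $\Lambda_\tau$.

\begin{lem}\label{unisolvent}
For every finite geometric simplicial complex $K$, the evaluation map $E(K)\to\prod_{\tau\in K}\R^{\Lambda_\tau}$ is an isomorphism.
\end{lem}

\begin{proof}
Remove a maximal simplex $\tau$ to obtain $K'$. By the last axiom of a system, the sequence
\[ 0\to E_0(\tau)\to E(K)\to E(K')\to0 \]
is exact. The set $\Lambda_\tau$ is a basis of the dual of $E_0(\tau)$, so the claim follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a system, and the split given by Lemma \ref{hull} for $E(\hat\tau_n)$. Part (a) is Lemma \ref{unisolvent} for the complex of faces of $T$. In (b), the jets of $u$ and $u'$ along $\tau$ lie in the same space $E(\tau)$. They are equal by Lemma \ref{unisolvent} for the complex of faces of $\tau$.

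We prove (c) for all admissible choices at once. If $S$ is a dilation followed by a translation, then $Sg_\tau$ differs from an admissible map for $S\tau$ by a rescaling of the last $n-k$ coordinates. This multiplies each functional by a nonzero constant, and so does not affect interpolation. We may therefore assume that $T$ has diameter $1$, has a vertex at the origin, and has inradius at least a fixed $\delta>0$.

The data consisting of an affine isomorphism from $\hat\tau_n$ to such a $T$, together with an admissible map for each face, range over a compact set. Pull the functionals back to $\hat\tau_n$. They are derivatives of order at most $r$ at points of a fixed finite set, and their coefficients depend continuously on the data. Their matrix on the fixed space $E(\hat\tau_n)$ is always invertible by (a), so its inverse is uniformly bounded. Hence
\[ \|\Pi u\|_{W^{m,\infty}(T)}\leq C\|u\|_{C^r(T)}, \]
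with $C$ depending only on $n$, $r$ and $\delta$.

Let $p\in P_m$ be the Taylor polynomial of $u$ at the origin. Since $\Pi p=p$, we have $u-\Pi u=(u-p)-\Pi(u-p)$. Taylor's theorem bounds $\|u-p\|_{C^m(T)}$ by a constant times $\|D^{m+1}u\|_{L^\infty(T)}$. This proves (c) for $h=1$, and scaling gives the general case.
\end{proof}

\section{A de Rham complex of maximal smoothness}

We now turn to differential forms, and assume throughout this section that $m\geq n$.

Let $\Spl_0(X)$ be the space of piecewise constant functions on $X$, modulo sets of $n$-dimensional measure zero. Gluing, Theorem \ref{extension} and Lemma \ref{hull} hold trivially in degree $0$. There are partial derivatives $\Spl_e(X)\to\Spl_{e-1}(X)$, given by shifting the multi-index if $e\geq2$ and by differentiating almost everywhere if $e=1$. They make the spaces
\[ \Omega^q(X)=\Spl_{m-q}(X)\otimes\textstyle\bigwedge^q(\R^n)^* \]
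into a complex under the exterior derivative. We say that a complex of forms \emph{resolves} $\R$ if its only cohomology consists of the constants in degree $0$.

\begin{lem}[Poincar\'e lemma]\label{poincare}
For every nonempty convex polytope $\tau\subset\R^n$, the complex $\Omega^*(\tau)$ resolves $\R$.
\end{lem}

\begin{proof}
We induct on $n$, starting with the trivial case $n=0$.

Suppose first that $\dim\tau=k<n$, and use Lemma \ref{normal}. A form is a sum of terms $y^\beta dy^\gamma\wedge\theta$, where $\theta$ is an $a$-form in the tangential variables. If $w=|\beta|+|\gamma|$, then the coefficients of $\theta$ lie in $\Spl^{(k)}_{m-w-a}(\tau)$, and the term is present exactly when $m-w-a\geq1$. So $\Omega^*(\tau)$ is a direct sum over $w$ of tensor products of two complexes. One factor is the weight $w$ part of the polynomial de Rham complex in $y$, which is exact for $w>0$. For $w=0$ every tangential term is present, since $a\leq k<m$. That summand is the complex of $\tau$ in $\R^k$, which resolves $\R$ by induction.

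Now let $\dim\tau=n$. Closed $0$-forms are constant. Let $\omega\in\Omega^q(\tau)$ be closed, with $q\geq1$. By Theorem \ref{extension}, extend its coefficients to obtain a compactly supported form $\tilde\omega$ on $\R^n$. It is polynomial off a finite set of hyperplanes. Choose a vector $v$ parallel to none of them, and put
\[ (Rf)(x)=\int_0^\infty f(x-tv)\,dt. \]

Suppose $f$ is a compactly supported spline of degree $e\geq0$ that is polynomial off these hyperplanes. The times at which the line $x-tv$ crosses the hyperplanes are affine functions of $x$. So $Rf$ is piecewise polynomial of degree at most $e+1$. For $|\alpha|\leq e$ we have $\partial^\alpha Rf=R\partial^\alpha f$ as distributions. The right side is continuous by dominated convergence, since every line in direction $v$ meets the hyperplanes in a finite set. Thus $Rf$ is of class $C^e$, and restricts to an element of $\Spl_{e+1}(\tau)$.

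Since $\partial_vRf=f$, Cartan's formula gives
\[ \tilde\omega=d(\iota_vR\tilde\omega)+\eta,\qquad\eta=\iota_vR\,d\tilde\omega, \]
and $\iota_vR\tilde\omega$ restricts to an element of $\Omega^{q-1}(\tau)$. If $q=n$, then $\eta=0$ and we are done. Otherwise $\eta$ restricts to a closed element of $\Omega^q(\tau)$ with $\iota_v\eta=0$. Its coefficients, and hence their jets, are constant along the segments in $\tau$ of direction $v$. So $\eta|_\tau$ is the pullback of a closed spline form on the image of $\tau$ in $\R^n/\R v$. It is exact by induction.
\end{proof}

Systems of $q$-forms are defined as in Definition \ref{system}, with $\Omega^q$ in place of $\Spl_m$ and with polynomial forms of degree at most $m-q$. For $q<m$, the arguments of Section \ref{sec:macro} give them degrees of freedom and error estimates. For $q=m=n$, there are no conditions between different simplices.

\begin{lem}\label{cohomology}
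Let $K$ be a finite geometric simplicial complex. Suppose that subcomplexes $E^*(\tau)\subseteq\Omega^*(\tau)$ are given for $\tau\in K$, each resolving $\R$ and restricting onto $E^*(\partial\tau)$. Then integration over simplices is a quasi-isomorphism from $E^*(K)$ to the simplicial cochains of $K$.
\end{lem}

\begin{proof}
Integration is a chain map by Stokes' theorem. It is a quasi-isomorphism when $K$ is empty or is the complex of faces of one simplex. Otherwise, remove a maximal simplex $\tau$ to obtain $K'$. The sequence
\[ 0\to E^*(K)\to E^*(K')\oplus E^*(\tau)\to E^*(\partial\tau)\to0 \]
is exact, and so is its analogue for simplicial cochains. Apply the five lemma and induct on the number of simplices.
\end{proof}

By Proposition \ref{fill} and Lemma \ref{poincare}, this lemma applies in particular to $\Omega^*$ itself.

\begin{proof}[Proof of Theorem \ref{derham}]
By Lemmas \ref{hull} and \ref{cohomology}, it suffices to find systems $E^0,\dots,E^n$ such that each $E^*(\tau)$ is a subcomplex resolving $\R$. Suppose this has been done in dimensions less than $k$, and fix a $k$-simplex $\tau$.

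By Lemma \ref{cohomology}, the inclusion $E^*(\partial\tau)\to\Omega^*(\partial\tau)$ is a quasi-isomorphism. Let $W^*\subseteq\Omega^*(\tau)$ be the preimage of $E^*(\partial\tau)$. Restriction is surjective, so
\[ \Omega^*(\tau)/W^*\cong\Omega^*(\partial\tau)/E^*(\partial\tau), \]
and this complex is exact. Therefore $W^*$ resolves $\R$.

As in Proposition \ref{exists}, choose finite-dimensional $\Gamma_\tau$-invariant subspaces $B^q\subseteq W^q$ that contain the polynomial forms and map onto $E^q(\partial\tau)$. Replacing $B^q$ by $B^q+dB^{q-1}$, we may assume that they form a subcomplex.

Put $E^n(\tau)=B^n$ and work downwards. Given $E^q(\tau)$ with $q\geq1$, choose primitives in $W^{q-1}$ for a basis of its closed elements. Let $E^{q-1}(\tau)$ be spanned by $B^{q-1}$ and the $\Gamma_\tau$-translates of these primitives. It is finite-dimensional by Lemma \ref{hull}. Its image under $d$ is exactly the space of closed elements of $E^q(\tau)$, because that space is invariant and contains $dB^{q-1}$. So $E^*(\tau)$ resolves $\R$. Transporting it to the other $k$-simplices completes the induction.
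\end{proof}

\section{Expansion in simplex splines}\label{sec:simplex}

In this last section we use the uniqueness statement in Proposition \ref{join} to prove Theorem \ref{span}.

Let $Z\subset\R^n$ be a set of $n+m+1$ points in general position, meaning that any $n+1$ of them are affinely independent. The \emph{simplex spline} $M_Z$ is the density of $\sum_{z\in Z}t_zz$, where $(t_z)$ is uniformly distributed on the standard $(n+m)$-simplex. For $m=0$ it is a multiple of the indicator function of $\conv Z$. We use the following facts from \cite{Mi}. For $m\geq1$, the function $M_Z$ is supported on $\conv Z$, is of class $C^{m-1}$, and is locally a polynomial of degree at most $m$ off the $(n-1)$-simplices spanned by $Z$. Each of its first derivatives is a linear combination of the functions $M_{Z\setminus\{z\}}$.

\begin{lem}\label{bspline}
Let $L$ be the complex of all subsets of $Z$. There is a nonzero cycle $b_Z\in C_{n-1}(L;I)$ such that the jumps of $M_Z$ are the polynomials $b_Z\langle x\rangle$.
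\end{lem}

\begin{proof}
Let $\sigma$ be an $(n-1)$-simplex of $L$. It is the only one in the hyperplane $H$ that it spans. The jumps of $M_Z$ along $H$ lie in $I(H)$, so they are determined by the jumps of the derivatives of order $m$. These derivatives are linear combinations of indicator functions of $n$-simplices of $L$. Hence the jump is a fixed polynomial on $\conv\sigma$, and is zero on the rest of $H$. These polynomials define $b_Z$. It is nonzero, since otherwise $M_Z$ would be a polynomial with compact support.

Suppose $n\geq2$, and let $\eta$ be an $(n-2)$-simplex of $L$. By general position, a generic point of $\conv\eta$ lies only in those $(n-1)$-simplices that contain $\eta$. The jumps along a small loop around $\conv\eta$ at this point sum to zero. This says that $\partial b_Z$ has coefficient zero on $\eta$. For $n=1$, the sum of all jumps is zero because $M_Z$ has compact support, and again $\partial b_Z=0$.
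\end{proof}

\begin{proof}[Proof of Theorem \ref{span}]
Let $f$ be the given function. Choose a mesh $K$ that covers its support and on whose simplices it is polynomial. Then $f=f_c$ almost everywhere for a chain $c\in C_n(K;P_m)$. Since $f$ is of class $C^{m-1}$, the cycle $\partial c$ lies in $C_{n-1}(K;I)$.

Choose $Y$ generic for $K$. For each $(n-1)$-simplex $\sigma$ of $K$, the set $\sigma\cup Y$ is in general position. So Lemma \ref{bspline} gives a nonzero cycle $b_{\sigma\cup Y}\in C_{n-1}(K*Y;I)$. The only simplex of $K$ on which it can have a nonzero coefficient is $\sigma$, and that coefficient is nonzero by Proposition \ref{join}(a). Since $I(\sigma)$ is one-dimensional, there are real numbers $\lambda_\sigma$ such that the cycle
\[ \partial c-\sum_\sigma\lambda_\sigma\,b_{\sigma\cup Y} \]
has coefficient zero on every simplex of $K$. By Proposition \ref{join}(a) again, this cycle vanishes. Therefore $f-\sum_\sigma\lambda_\sigma M_{\sigma\cup Y}$ has no jumps. It is a polynomial with compact support, and so
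\[ f=\sum_\sigma\lambda_\sigma\,M_{\sigma\cup Y}.\qedhere \]
\end{proof}

\begin{rmk}
Bases for the span of the simplex splines on a fixed set of knots in general position were studied by Dahmen and Micchelli \cite{DM}. In Theorem \ref{span}, the function is not assumed to lie in such a span, and the vertices of its mesh need not be in general position.
\end{rmk}

\end{document}
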